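\documentclass[11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\setlist[enumerate]{label=\textup{(\alph*)},nosep}
\newcommand{\A}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\E}{\mathbb E}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\atb}{\alpha_{\mathrm{tb}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diam}{diam}

\title{Short-range stability of gapped phases implies stability under all summable long-range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
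We prove that a gapped system of lattice fermions or spins which is stable under rapidly decaying perturbations is stable under every weak few-body perturbation whose terms are summable at each site. The unperturbed Hamiltonian has finite range and locally indistinguishable ground states. It need not be commuting or frustration-free, and the perturbation need not decay in space. In particular, pair interactions with any power-law exponent larger than the dimension are allowed, and this threshold is optimal. The ground state splitting is stretched exponentially small in the volume. We also obtain automorphic equivalence and a summable form of the local perturbations perturb locally (LPPL) principle. The proof uses no Lieb-Robinson bound for the long-range dynamics.
\end{abstract}

\tableofcontents

\section{Introduction}

A spectral gap is the standing hypothesis in the theory of quantum phases at zero temperature. Clustering of correlations~\cite{HK}, automorphic equivalence~\cite{HW,BMNS} and the many-body adiabatic theorem~\cite{BRF} all rest on it. For these results to describe a real system, the gap must survive the interactions that a model Hamiltonian leaves out, and those interactions usually have power-law tails.

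We therefore consider Hamiltonians
\[
H_0+V,\qquad V=\sum_{Z\subset\Lambda}V(Z),
\]
on a finite $D$-dimensional lattice $\Lambda$, where $H_0$ is gapped and of finite range. The question is for which $V$ the gap stays open, uniformly in the volume.

For \emph{short-range} $V$, stability is known for commuting projector models with topological order~\cite{BHM,BH}, for frustration-free models with local topological quantum order (LTQO)~\cite{MZ,NSY22}, and for free fermions~\cite{Has,DRS}. The method of Michalakis and Zwolak~\cite{MZ} also allows power laws with a large exponent, and then gives a polynomially small ground state splitting.

For \emph{long-range} $V$, the bottleneck of this method is the Lieb-Robinson bound. Let $\atb$ be the decay exponent of a pair interaction. Assuming a gap, Teufel and Wessel~\cite{TW} prove automorphic equivalence for $\atb>3D+1$ and LPPL for $\atb>2D$, and they name gap stability as a possible application of their bounds. Teufel~\cite{Teu} obtains propagation estimates without loss of decay for $\atb>2D$ and reports their application to the gap of weakly interacting fermions. He also shows that such estimates fail for slower decay. The energy, however, is extensive for all $\atb>D$, a range that includes dipolar interactions in two dimensions. In this range, stability was proved by Lapa and Levin~\cite{LL} for classical symmetry-breaking $H_0$ and by Yin and Lucas~\cite{YL} for stabilizer codes. Both proofs use that the excitations of $H_0$ can be listed exactly.

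The purpose of this paper is to show that no such structure is needed. To give the result in a simple case, let $H_0$ be any finite-range Hamiltonian on a $D$-dimensional torus with $N$ sites, whose ground states are locally indistinguishable and separated from the rest of the spectrum by a gap $\gamma$. Suppose that this gap does not close under weak perturbations that decay with \emph{some} power, however large. Then there are $\epsilon,c>0$, independent of $N$, such that for every pair interaction with
\[
\sup_x\sum_y\norm{V(\{x,y\})}\le\epsilon
\]
the gap of $H_0+V$ is at least $\gamma/3$ and the ground states split by at most $2e^{-N^c}$, for all large $N$. Distances do not appear in this condition. It covers all $\atb>D$, mean-field couplings, and couplings along an arbitrary sparse graph. The hypothesis on $H_0$ holds for frustration-free LTQO models with local gaps, such as non-abelian string-nets and the AKLT chain, and for gapped free fermions, including Chern insulators.

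The proof is an iteration of Schrieffer-Wolff transformations as in~\cite{BHM,DRSch,YL,DKLOR}, with the shrinking analyticity radii of Moser's method~\cite{Mos}. In each step we must invert $H_0+W$, where $W$ is long-range and of strength $\epsilon$, on a vector created by an operator on $n\gg1/\epsilon$ sites. Expanding $W$ term by term costs a factor $\epsilon n$ per order. We instead write $W$ as the mean of a random sparse interaction and use a fresh sample in every order. An order then costs $O(\epsilon)$ in the Hilbert space norm and only a constant factor in the size of the support. To make this work without frustration-freeness, we prove a many-body Combes-Thomas estimate, and we show how to realize a small vector by a local operator of small norm.

Section~\ref{sec:frame} fixes the setting and the assumptions. Section~\ref{sec:stab} states the stability theorem and proves its central step. Automorphic equivalence and LPPL follow in Section~\ref{sec:auto}, and Section~\ref{sec:comments} discusses the assumptions. The remaining proofs are in the appendices.

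\section{Mathematical framework}\label{sec:frame}

\subsection{Lattice and operator algebras}

Let $\Lambda$ be a finite connected graph with $N$ vertices and graph distance $d$, whose balls satisfy
\[
|B_x(r)|\le C_{\mathrm V}(1+r)^D .
\]
This includes the surface-regular graphs of~\cite{TW}. We write $Z_r=\{y: d(y,Z)\le r\}$ for the fattening of a set $Z$.

Either every site carries a spin of dimension at most $\mathfrak s$, or every site carries at most $\mathfrak s$ fermionic modes. The algebra of the sites in $Z$ is $\A_Z$, and $\A_Z^+$ is its even part. For spins, all operators count as even. Even operators commute with all operators of disjoint support. Ordered products of single-site Weyl or Majorana unitaries are called \emph{monomials}. Every $A\in\A_Z$ is a combination of at most $e^{C|Z|}$ monomials with coefficients bounded by $\norm A$.

For any operator $O$ let
\[
\delta_r(O,Z)=\inf_{O'\in\A_{Z_r}}\norm{O-O'} .
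\]
A minimizer is called a \emph{truncation} of $O$ to $Z_r$. We choose it with the parity of $O$, and self-adjoint if $O$ is.

\subsection{Interactions}

An \emph{interaction} $\Phi$ is a family of terms $\Phi_b\in\A^+_{Z_b}$ with $Z_b\neq\emptyset$. We denote its sum by the same letter. The sets may repeat, and the terms need not be self-adjoint. If they are, we call $\Phi$ self-adjoint. The \emph{size} of a term is $|Z_b|$. The \emph{density} of a family of sets $Z_b$ with weights $w_b\ge0$ is $\sup_x\sum_{b:\,x\in Z_b}w_b$. Fattening all sets by $r$ multiplies the density by at most $C_{\mathrm V}(1+r)^D$.

Perturbations are measured in the norm
\begin{equation}\label{eq:norm}
\norm\Phi_\mu=\sup_x\sum_{b:\,x\in Z_b}e^{\mu|Z_b|}\norm{\Phi_b},
\end{equation}
which contains no distances. We also use the norm $\norm\Phi_{\alpha,k}$ of~\cite{TW}, in which $e^{\mu|Z_b|}$ is replaced by $|Z_b|^k(1+\diam Z_b)^\alpha$.

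\subsection{The unperturbed Hamiltonian}

Let $H_0=\sum_xh_x$ with $h_x=h_x^*\in\A^+_{B_x(\rho)}$ and $\norm{h_x}\le1$. Let $P$ be the spectral projection for its $g$ lowest eigenvalues, and put
\[
Q=1-P,\qquad \omega(A)=g^{-1}\Tr(PA),\qquad E_0=\omega(H_0),\qquad H=(H_0-E_0)Q .
\]
Negative powers of $H$ are defined to be zero on $\ran P$.

\begin{assumption}[Gap and local indistinguishability]\label{as:gap}
The $g$ lowest eigenvalues of $H_0$ are separated from the others by at least $\gamma>0$, so that $H\ge\gamma Q$. For some $\beta>0$, all $x$ and all $A\in\A_{B_x(N^\beta)}$,
\begin{equation}\label{eq:ind}
\norm{PAP-\omega(A)P}\le e^{-N^\beta}\norm A .
\end{equation}
\end{assumption}

For a unique ground state, \eqref{eq:ind} is trivially true. The second assumption is the part of short-range stability that we use.

\begin{assumption}\label{as:stab}
There are $a,C_0>0$ with the following property. If the operators $T_x$, $x\in\Lambda$, are even and self-adjoint and satisfy
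\begin{equation}\label{eq:T}
T_xP=0,\qquad \norm{T_x}\le1,\qquad \delta_r(T_x,\{x\})\le(1+r)^{-a}\quad\text{for all }r\geq0,
\end{equation}
then $\sum_xT_x\le C_0H$.
\end{assumption}

We call $D,C_{\mathrm V},\mathfrak s,\rho,\gamma,\beta,a,C_0$ the \emph{data}. Constants $C,c>0$ depend only on the data and on the parameters fixed in the statement at hand. Throughout, $N$ is larger than such a constant.

\begin{proposition}\label{prop:ex}
Given Assumption~\ref{as:gap}, each of the following conditions implies Assumption~\ref{as:stab}, with constants independent of $N$.
\begin{enumerate}
\item \emph{Short-range stability.} There are $\alpha,\epsilon_1>0$ such that the $g$-th and $(g+1)$-th eigenvalues of $H_0+\Phi$ differ for every self-adjoint $\Phi$ with $\norm\Phi_{\alpha,0}\le\epsilon_1$.
\item \emph{Frustration-freeness with LTQO and local gaps.} All $h_x\ge0$ and $\ker H_0=\ran P$. Let $H_{x,r}$ be the sum of the $h_y$ supported in $B_x(r)$, and let $P_{x,r}$ project onto its kernel. For all integers $r\le N^\beta$ and all $A\in\A_{B_x(r)}$,
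\[
1-P_{x,2r}\le(2+r)^{C}H_{x,2r},\qquad
\norm{P_{x,2r}AP_{x,2r}-\omega(A)P_{x,2r}}\le Ce^{-r^\beta}\norm A .
\]
\item \emph{Free fermions.} $H_0$ is quadratic in the fermionic operators and $g=1$.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app:ex}. Condition (b) is the setting of~\cite{MZ,NSY22} with stretched exponential LTQO, and it implies \eqref{eq:ind} with a smaller $\beta$. Examples are string-net models on a torus~\cite{QW} and parent Hamiltonians of injective matrix product states on a ring~\cite{MZ,NSY22}.

\section{Stability of the gap under long-range interactions}\label{sec:stab}

Assumptions~\ref{as:gap} and~\ref{as:stab} are in force from now on, except in Appendix~\ref{app:ex}.

\begin{theorem}\label{thm:main}
Fix the data and $\mu>0$. Then there are $\epsilon,c,N_0>0$ such that the following holds for all systems with $N\ge N_0$. For every interaction $V$ with $\norm V_\mu\le\epsilon$ there is $E\in\mathbb C$ such that $H_0+V$ has exactly $g$ eigenvalues, counted with algebraic multiplicity, in the disc $|\zeta-E|\le e^{-N^c}$. All other eigenvalues satisfy $\operatorname{Re}(\zeta-E)\ge\gamma/2$.
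\end{theorem}

By Proposition~\ref{prop:ex}(a), stability in $\norm\cdot_{\alpha,0}$ for one $\alpha$ thus implies stability in a norm without spatial decay. The perturbations are those treated in~\cite{YL} for stabilizer codes. We allow $V\ne V^*$ because the bound on the splitting is obtained from analyticity in $V$. Theorem~\ref{thm:main} is deduced in Appendix~\ref{app:split} from the following normal form.

\begin{theorem}\label{thm:nf}
Fix the data, $\mu>0$ and $q\ge1$. Then there are $\epsilon,N_0>0$ such that the following holds for $N\ge N_0$ and $\norm V_\mu\le\epsilon$. There are finitely many interactions $S_j$ with $\sum_j\norm{S_j}_{0,q}\le1$ such that $U=e^{-S_0}e^{-S_1}\cdots$ satisfies
\[
U^{-1}(H_0+V)U=E+H+W+R ,
\]
where $E\in\mathbb C$, $WP=PW=0$, $\norm{H^{-1/2}WH^{-1/2}}\le1/4$ and $\norm R\le N^{-q}$. Moreover, $\norm{U^{-1}AU}\le2e^{\mu|Y|}\norm A$ for all $A\in\A_Y^+$. If $V$ is self-adjoint, the $S_j$ are anti-self-adjoint.
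\end{theorem}

The rest of this section solves the linearized problem behind Theorem~\ref{thm:nf}. The nonlinear iteration is in Appendix~\ref{app:kam}.

\subsection{Local operators and the ground space}

The first two lemmas are proved in Appendix~\ref{app:filter}.

\begin{lemma}\label{lem:few}
After decreasing $\beta$, we have $\beta\le1/3$ and $\norm{H_0-E_0-H}\le e^{-N^\beta}$, and \eqref{eq:ind} holds for all $A\in\A_Z$ with $|Z|\le N^\beta$.
\end{lemma}

We keep this $\beta$. The next lemma gives a version of the quasi-local inverse Liouvillian whose norm is governed by $\norm{AP}$ and not by $\norm A$.

\begin{lemma}\label{lem:inv}
Let $A\in\A_Z^+$ and $\vartheta>0$ with $\norm{AP}\le\vartheta$, and put $L=|Z|\,\norm A\,(1+\vartheta^{-2}\norm A^2)$. Then there is an even operator $J$ with
\[
JP=H^{-1}AP,\qquad PJ=0,\qquad\norm J\le C\vartheta,\qquad\delta_r(J,Z)\le CLe^{-r^\beta}.
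\]
Its truncation $J'$ to $Z_r$ satisfies $\norm{[H,J-J']}\le CL|Z|e^{-r^\beta/2}$.
\end{lemma}

For an integer $m\ge\max\{2,|Z|\}$, let $\cL(Z,m)$ be the set of operators $O$ with
\[
\norm O\le m\qquad\text{and}\qquad\delta_r(O,Z)\le m\,e^{-(r/m)^\beta}\quad\text{for all }r\ge0 .
\]
Let $\cL_0(Z,m)$ consist of its even self-adjoint elements $T$ with $TP=0$. A \emph{null interaction} is a finite sum $W=\sum_bz_bT_b$ with $z_b\in\mathbb C$ and $T_b\in\cL_0(Z_b,m_b)$. With constants $c_1,c_2,\nu$ provided by the next proposition, define the \emph{hull} of a term by $\hat Z_b=(Z_b)_{m_b^{c_1}}$, and put
\[
[W]=\sup_x\sum_{b:\,x\in\hat Z_b}|z_b|\,m_b^{c_2},\qquad
[W]_2=\sup_x\sum_{b:\,x\in\hat Z_b}|z_b|\,m_b^{2c_2}.
\]
A \emph{weight} is a function $\phi\colon\Lambda\to[0,\infty)$ with $|\phi(x)-\phi(y)|\le d(x,y)^\nu$.

\begin{proposition}\label{prop:ct}
There are integers $c_1,c_2\ge2$ and numbers $\nu,\theta\in(0,1)$ such that $C_{\mathrm V}(1+m^{c_1})^Dm^{c_1+1}\le m^{c_2}$ for all $m\ge2$ and the following holds. Every null interaction satisfies $\norm{H^{-1/2}WH^{-1/2}}\le C[W]$. For every weight $\phi$ there is an operator $\Gamma_\phi\ge1$ such that $\norm{\Gamma_{\phi'}\psi}\le\norm{\Gamma_\phi\psi}$ whenever $\phi'\le\phi$, and
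\begin{enumerate}
\item $\norm{\Gamma_\phi H^{-1/2}\Gamma_\phi^{-1}}\le C$;
\item $\norm{\Gamma_\phi H^{-1/2}WH^{-1/2}\Gamma_\phi^{-1}}\le C[W]$ if $\phi$ is constant on each hull of $W$;
\item $\norm{\Gamma_\phi AP}\le C|Z|\norm A$ if $A\in\A_Z^+$ and $\phi=d(\cdot,Z)^\nu$;
\item $\norm{T\Gamma_\phi^{-1}}\le m^{c_2}e^{-\theta\ell}$ if $T\in\cL_0(Z,m)$ and $\phi\ge\ell$ on its hull.
\end{enumerate}
\end{proposition}

The operator $\Gamma_\phi$ penalizes excitations located where $\phi$ is large, so (a) and (b) are many-body analogues of the Combes-Thomas estimate~\cite{CT}. What matters is that their constants do not depend on the number of excitations. The proof is in Appendices~\ref{app:dom} and~\ref{app:ct}. It is the only place where Assumption~\ref{as:stab} enters.

\subsection{Sampling a null interaction}

A dense long-range interaction connects all sites, so part (b) would apply to it only with a constant weight. We therefore replace it by a sparse one with the same mean. Random sparsification of Hamiltonians is familiar from quantum simulation~\cite{Cam}, and resolving conflicts by size is a standard device in randomized rounding~\cite{BKNS}.

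For $\eta>0$ let $\mathsf F(x,y)=e^{-\eta d(x,y)^\nu}$. Let $f_\eta\ge1$ be a bound on its row sums that depends only on $\eta$ and the data.

\begin{lemma}\label{lem:sample}
Let $W$ be a null interaction with $[W]_2\le\bar w$ and $|\hat Z_b|\le n$ for all $b$. There is a matrix $\mathsf K$ with non-negative entries and row sums at most $2$ such that the following holds. Let $\mathcal B$ be any subset of the terms, let $\mathfrak m\ge f_\eta n$, and let $\phi$ be a weight with $\sum_xe^{-\eta\phi(x)}\le\mathfrak m$. Then there are a random null interaction $\tilde W=\sum_{b\in\mathcal B}\tilde z_bT_b$ and a random weight $\phi'\le\phi$, taking finitely many values, such that
\begin{enumerate}
\item $\E\tilde z_b=z_b$ for $b\in\mathcal B$, and $\E e^{-\eta\phi'}\le\mathsf Ke^{-\eta\phi}$ pointwise;
\item for every outcome, $[\tilde W]\le8f_\eta\bar w$ and $\sum_xe^{-\eta\phi'(x)}\le16\mathfrak m$;
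\item for every outcome, the hulls of the terms with $\tilde z_b\ne0$ are disjoint and $\phi'$ is constant on each of them.
\end{enumerate}
\end{lemma}

\begin{proof}
Discard terms with $z_b=0$. Put $\pi_b=|z_b|m_b^{c_2}/(4f_\eta\bar w)$, so that
\begin{equation}\label{eq:load}
\sum_{b:\,x\in\hat Z_b}|\hat Z_b|\,\pi_b\le\frac1{4f_\eta}\qquad\text{for all }x .
\end{equation}
Let $\mathsf P(x,y)$ be the sum of $\pi_b$ over all terms of $W$ whose hull contains $x$ and $y$, and let $\mathsf K=\sum_{k\ge0}(\mathsf F\mathsf P)^k$. By \eqref{eq:load}, its row and column sums are at most $2$.

Activate each $b\in\mathcal B$ independently with probability $\pi_b$. Let $\phi^*(x)$ be the minimum of $\phi(x)$ and all sums
\[
\phi(u_1)+d(v_1,u_2)^\nu+\dots+d(v_{k-1},u_k)^\nu+d(v_k,x)^\nu ,
\]
where $b_1,\dots,b_k$ are distinct active terms and $u_i,v_i\in\hat Z_{b_i}$. Then $\phi^*$ is a weight. It is constant on each active hull, because a chain can be extended by that hull or stopped in it. Bounding a maximum by a sum and using independence gives $\E e^{-\eta\phi^*}\le\mathsf Ke^{-\eta\phi}$.

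Now condition on $b$ being active. In a chain through $b$, drop the part before it leaves $\hat Z_b$. This gives
\[
\E\bigl[e^{-\eta\phi^*}\mid b\text{ active}\bigr]\le\mathsf K\bigl(e^{-\eta\phi}+\mathsf F1_{\hat Z_b}\bigr),
\]
and the sum of the right side over all sites is at most $4\mathfrak m$. Call an outcome good if $\sum_xe^{-\eta\phi^*(x)}\le16\mathfrak m$. By Markov's inequality, the outcome is good with conditional probability at least $3/4$.

Order the terms by decreasing size of their hulls. Keep $b$ if it is active, the outcome is good, and no earlier active hull meets $\hat Z_b$. The last condition fails with probability at most
\[
\sum_{x\in\hat Z_b}\ \sum_{b':\,x\in\hat Z_{b'}}\pi_{b'}\frac{|\hat Z_{b'}|}{|\hat Z_b|}\le\frac14 .
\]
So $b$ is kept with probability $\pi_b'\ge\pi_b/2$. Set $\tilde z_b=z_b/\pi_b'$ if $b$ is kept and $\tilde z_b=0$ otherwise. Set $\phi'=\phi^*$ for good outcomes and $\phi'=\phi$ otherwise. The kept hulls are disjoint, so $[\tilde W]\le\max_b2|z_b|m_b^{c_2}/\pi_b=8f_\eta\bar w$. The other claims hold by construction.
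\end{proof}

\subsection{The linearized problem}

The next proposition is the central step. Its point is that the accuracy $n^{-p'}$ can be made as good as we like, while the exponents in the bounds on sizes and norms stay fixed.

\begin{proposition}\label{prop:lin}
Let $0<\kappa\le1/8$ and $p'\ge1$. There are $\bar w,n_*>0$ such that the following holds for $n\ge n_*$ with $n^2\le N^\beta$, and $r=n^{\kappa/(8D)}$.

Let $W=\sum_bz_bT_b$ be a null interaction with $[W]_2\le\bar w$ and $m_b^{c_2}\le n$. Let $W'=\sum_bz_bT_b'$, where $T_b'$ is the truncation of $T_b$ to $(Z_b)_r$, and assume $\norm{T_b-T_b'}\le e^{-r^\beta/2}$. Let $\Phi$ be an interaction with sizes at most $n^{1+\kappa/8}$. Then
\begin{equation}\label{eq:lin}
\Phi-[H_0+W',S]=E+\sum_ky_kG_k
\end{equation}
with $E,y_k\in\mathbb C$, an interaction $S$, and self-adjoint $G_k\in\A^+_{Y_k}$, such that
\begin{enumerate}
\item all sets $Y_k$ and all terms of $S$ have size at most $n^{1+\kappa/2}$;
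\item $\norm S_0$ and the density of $(Y_k,|y_k|)$ are at most $n^{15}\norm\Phi_0$;
\item $\norm{G_k}\le1$ and $\norm{G_kP}\le n^{-p'}$.
\end{enumerate}
If $\Phi$ is self-adjoint and the $z_b$ are real, then $S$ can be chosen anti-self-adjoint and the $y_k$ real.
\end{proposition}

\begin{proof}
We write $\approx$ for equality up to $e^{-n^c}$ in norm, and take $n_*$ large enough to absorb constants. Put
\[
\ell=\frac{(p'+4)\log n}\theta,\qquad\eta=\frac{\kappa\theta}{16(p'+4)},\qquad I=\Bigl\lceil\frac{\kappa\log n}{16\log16}\Bigr\rceil .
\]
Then $e^{\eta\ell}=n^{\kappa/16}$ and $16^I\le16n^{\kappa/16}$. Write each term $\Phi_b$ as a scalar plus $wA$, where $w=2\norm{\Phi_b}$, $A\in\A_Z^+$, $\norm A\le1$ and $\omega(A)=0$. By Lemma~\ref{lem:few}, $PAP\approx0$. Fix one such $A$.

\emph{Step 1: a random Neumann series.}
Let $\phi_0=d(\cdot,Z)^\nu$ and $\psi_0=H^{-1}AP$. Given $\phi_i$, call a term of $W$ \emph{near} if $\phi_i\le\ell$ somewhere on its hull, and \emph{far} otherwise. Apply Lemma~\ref{lem:sample} to $\phi_i$, the near terms and $\mathfrak m=16^if_\eta n^{1+\kappa/8}$. This gives $\tilde W_i$ and $\phi_{i+1}$ for $0\le i<I$. Put
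\[
\psi_{i+1}=-H^{-1}\tilde W_i\psi_i .
\]
Proposition~\ref{prop:ct}(b) and $\phi_{i+1}\le\phi_i$ give
\[
\norm{\Gamma_{\phi_{i+1}}H^{1/2}\psi_{i+1}}\le\lambda\norm{\Gamma_{\phi_i}H^{1/2}\psi_i},\qquad\lambda=Cf_\eta\bar w .
\]
With parts (a) and (c) of that proposition we obtain, for every outcome,
\begin{equation}\label{eq:psi}
\norm{\psi_i}\le\norm{\Gamma_{\phi_i}\psi_i}\le n^2\lambda^i .
\end{equation}
Since $I$ is proportional to $\log n$, we can choose $\bar w$ independently of $n$ so that $[\tilde W_i]\le1$ and $\lambda^{I-1}\le n^{-p'-5}$.

The sets $\Omega_i=\{\phi_i\le\ell\}$ increase with $i$. The set $\Omega_i$ contains $Z$ and the hulls of $\tilde W_0,\dots,\tilde W_{i-1}$. Also
\[
|\Omega_I|\le e^{\eta\ell}\sum_xe^{-\eta\phi_I(x)}\le Cn^{1+\kappa/4}.
\]
Because the hulls of $\tilde W_i$ are disjoint, $\norm{\tilde W_i}\le|\Omega_I|\le n^2$. Let $\tilde W_i'$ be $\tilde W_i$ with $T_b'$ in place of $T_b$. Then $\tilde W_i'\approx\tilde W_i$.

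\emph{Step 2: local operators.}
Let $J_0$ be the truncation to $Z_r$ of the operator that Lemma~\ref{lem:inv} assigns to $A$ with $\vartheta=1$. Given $J_i$, apply the lemma to $-\tilde W_i'J_i$ with $\vartheta=2n^4$, and let $J_{i+1}$ be the truncation to $(\Omega_{i+1})_{(i+2)r}$. By induction, $\norm{J_i}\le Cn^4$ and
\begin{equation}\label{eq:J}
J_iP\approx\psi_i,\qquad[H_0,J_i]P\approx H\psi_i,\qquad PJ_i\approx0,\qquad P[H_0,J_i]\approx0 .
\end{equation}
Indeed, each step multiplies the previous error by at most $n^C$ and adds an error $n^Ce^{-r^\beta/2}$. There are only $O(\log n)$ steps, so the total error is at most $e^{-n^c}$. The choice of $\vartheta$ is admissible by \eqref{eq:psi}. Note that $J_i$ depends only on the samples with index less than $i$.

\emph{Step 3: regrouping.}
Let $G^+=\sum_{i<I}[H_0+\tilde W_i',J_i]$. By \eqref{eq:J} and the recursion for $\psi_i$,
\[
PG^+\approx0,\qquad G^+P\approx\sum_{i<I}(H+\tilde W_i)\psi_i=QAP+\tilde W_{I-1}\psi_{I-1}.
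\]
The last term has norm at most $n^{-p'-1}$. Repeat the construction independently for $A^*$ and $W^*$, obtaining $J_i^-$ and $G^-$. Then $G=A-G^+-(G^-)^*$ satisfies $\norm{GP},\norm{PG}\le n^{-p'}$.

Put $S_A=\E\sum_{i<I}\bigl(J_i-(J_i^-)^*\bigr)$. Given the earlier samples, the mean of $\tilde W_i'$ is the sum of the near terms of $W'$. Therefore
\[
A-[H_0+W',S_A]=\E G-\E\sum_{i<I}\ \sum_{b\text{ far}}z_b[T_b',J_i]+\dots,
\]
where the dots stand for the analogous commutators of far terms with $(J_i^-)^*$. For a far term, Proposition~\ref{prop:ct}(d) and \eqref{eq:psi} give $\norm{T_b\psi_i}\le n^3e^{-\theta\ell}=n^{-p'-1}$. By \eqref{eq:J}, we have $[T_b',J_i]P\approx T_b\psi_i$ and $P[T_b',J_i]\approx0$. So these commutators, and likewise those with $(J_i^-)^*$, satisfy the same two bounds as $G$.

\emph{Step 4: sizes and densities.}
Let $\Omega$ be the fattening by $Ir+2\rho$ of the union of the two sets $\Omega_I$. It supports $G$ and all $J_i$ and $J_i^-$, and $|\Omega|\le\frac12n^{1+\kappa/2}$. By Lemma~\ref{lem:sample}(a), the probability of $x\in\Omega_I$ is at most $e^{\eta\ell}(\mathsf K^I\mathsf F1_Z)(x)$, and $\mathsf K$ does not depend on $A$.

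Consider the sets $\Omega$ for all terms of $\Phi$ and all outcomes, weighted by $w$ times the probability of the outcome. Their density is at most
\[
C(Ir)^De^{\eta\ell}\,2^If_\eta\norm\Phi_0\le n\norm\Phi_0 .
\]
Hence $S=\sum wS_A$, with one term for each $A$ and each outcome, satisfies (a) and (b).

A commutator with $T_b'$ vanishes unless $(Z_b)_r$ meets $\Omega$. The sets $(Z_b)_r$ have size at most $n$, and with weights $|z_b|$ they have density at most $n$. The unions of intersecting pairs, weighted by the product of the weights and counted for all $i$, therefore have density at most $n^5\norm\Phi_0$. Finally, $G$ and the commutators have norm at most $n^7$. Divide them by $n^7$ and split them into real and imaginary parts. This gives \eqref{eq:lin} with (a)--(c).

In the self-adjoint case, average \eqref{eq:lin} with its adjoint. This replaces $S$ by $(S-S^*)/2$ and $y_k$ by $\operatorname{Re}y_k$.
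\end{proof}

\section{Automorphic equivalence and LPPL}\label{sec:auto}

Let $P_V$ be the Riesz projection for the $g$ low eigenvalues in Theorem~\ref{thm:main}, and let $\omega_V(A)=g^{-1}\Tr(P_VA)$.

\begin{theorem}\label{thm:auto}
Fix the data, $\mu>0$ and $q\ge1$. Then there are $\epsilon,C,N_0>0$ such that the following holds for $N\ge N_0$ and $\norm V_\mu,\norm{V'}_\mu\le\epsilon$.
\begin{enumerate}
\item If $V$ is self-adjoint, then $\norm{P_V-UPU^*}\le CN^{-q}$, where $U$ is the unitary generated in unit time by a self-adjoint interaction $\Psi(t)$ with $\int_0^1\norm{\Psi(t)}_{0,q}\,dt\le1$.
\item For $A\in\A_Y^+$, the function $V\mapsto\omega_V(A)$ is analytic, and
\begin{equation}\label{eq:lppl}
|\omega_V(A)-\omega_{V'}(A)|\le Ce^{\mu|Y|}\norm A\,\norm{V-V'}_\mu .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
In Theorem~\ref{thm:nf}, the operator $H+W$ vanishes on $\ran P$, and on $\ran Q$ its real part is at least $3\gamma/4$. Thus
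\begin{equation}\label{eq:res}
\norm{(\zeta-H-W)^{-1}}\le\frac1{\min\{|\zeta|,\,3\gamma/4-\operatorname{Re}\zeta\}}\qquad\text{for }\operatorname{Re}\zeta<3\gamma/4,\ \zeta\neq0 .
\end{equation}
Integrating over $|\zeta|=\gamma/4$ gives $\norm{U^{-1}P_VU-P}\le CN^{-q}$. This proves (a), with $\Psi$ running through multiples of the $iS_j$. It also gives $|\omega_V(A)|\le2\norm{U^{-1}AU}\le4e^{\mu|Y|}\norm A$. The projection $P_V$ is analytic in $V$, since it is locally given by a fixed contour. After halving $\epsilon$, Cauchy's estimate yields \eqref{eq:lppl}.
\end{proof}

The corresponding results of~\cite{TW} assume a gap along the whole path and $\atb>3D+1$ or $\atb>2D$. Here the gap is a conclusion and no decay is assumed.

Inequality \eqref{eq:lppl} is the form that LPPL takes without geometry. Choose any $O_y\in\A^+_{\{y\}}$ with $\norm{O_y}\le1$, one for each site, and differentiate in the direction $\sum_ye^{i\vartheta_y}O_y$ with suitable phases. This gives
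\[
\sum_{y\in\Lambda}\Bigl|\frac{d}{dt}\,\omega_{V+tO_y}(A)\Big|_{t=0}\Bigr|\le Ce^{\mu|Y|}\norm A .
\]
So the total influence of all sites on a local observable is bounded. For a weak pair interaction with $\atb>D$, \eqref{eq:lppl} also shows that cutting off the tail at range $R$ changes local expectations by $O(R^{D-\atb})$.

\section{Comments on the assumptions}\label{sec:comments}

Summability cannot be dropped, as was argued variationally in~\cite{LL}. Here is a direct proof that the gap closes. On a torus take
\[
H_0=\sum_x\tfrac12(1-\sigma^3_x),\qquad V=-\sum_{\{x,y\}}J_{xy}\sigma^1_x\sigma^1_y,\qquad J_{xy}=\epsilon\,d(x,y)^{-\atb},
\]
with $0\le\atb\le D$. Then $\bar J=\sum_yJ_{xy}$ diverges with the volume. Suppose the ground state $\psi$ is unique, and let $O_x=\sum_yJ_{xy}\sigma_y^1$. Comparing with the state in which all $\sigma^1_x=1$ shows that $\langle\psi,\sigma_x^1O_x\psi\rangle\ge\bar J-1$ for some $x$. The vector $O_x\psi$ is orthogonal to $\psi$ by symmetry. Hence the gap is at most
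\[
\frac{\langle\psi,[O_x,[H_0+V,O_x]]\psi\rangle}{2\norm{O_x\psi}^2}\le\frac{\sum_yJ_{xy}^2}{(\bar J-1)^2}\le\frac{\epsilon\bar J}{(\bar J-1)^2}\longrightarrow0 .
\]

Assumption~\ref{as:gap} alone is not enough either, even for on-site perturbations of a commuting model~\cite{BHM}. By Proposition~\ref{prop:ex}(a), Assumption~\ref{as:stab} is necessary for stability in any of the norms $\norm\cdot_{\alpha,0}$.

Our results have the following limits. We need $H_0$ of finite range and the exponential weight on sizes in \eqref{eq:norm}. We do not track the spatial decay of $\Psi$ when $V$ decays. The exponent $c$ in Theorem~\ref{thm:main} is not optimal, and for stabilizer codes~\cite{YL} gives a better bound on the splitting.

\appendix

\section{Proof of the lemmas on filters}\label{app:filter}

Let $\Delta=(H_0-E_0)P$, so that $H_0=E_0+H+\Delta$. Applying \eqref{eq:ind} to each $h_x$ gives $\norm\Delta\le Ne^{-N^\beta}$. Decrease $\beta$ so that $\beta\le1/3$ and $\norm\Delta\le e^{-N^\beta}$. We often use that an operator of norm $O(e^{-N^\beta})$ has $\delta_r=O(e^{-r^\beta})$, because $Z_r=\Lambda$ for $r\ge N$.

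The only Lieb-Robinson bound that we need is the one for $H_0$~\cite{LR,NSY18}:
\[
\delta_r(e^{itH_0}Ae^{-itH_0},Z)\le C|Z|\norm A\,e^{v|t|-r}\qquad\text{for }A\in\A_Z .
\]
It follows by comparison with the dynamics restricted to $Z_r$. Since the $h_x$ are even, it holds for odd $A$ too. The dynamics $\tau_t(A)=e^{itH}Ae^{-itH}$ differs from that of $H_0$ by at most $2|t|\norm\Delta\norm A$.

Following~\cite{HW,BMNS}, we use two filters
\[
\cF(A)=\int w_0(t)\,\tau_t(A)\,dt,\qquad\cI(A)=\int w_1(t)\,\tau_t(A)\,dt .
\]
Let $u\neq0$ be a function of Gevrey class $4/3$ supported in $(-\gamma/2,\gamma/2)$. Let $w_0$ be the convolution of $|\hat u|^2$ with $e^{-|t|^{1/2}}$, normalized to have integral one. Then $w_0$ is bounded above and below by multiples of $e^{-|t|^{1/2}}$, and its Fourier transform vanishes outside $(-\gamma,\gamma)$.

Define $w_1$ by $\int w_1(t)e^{it\xi}dt=\chi(\xi)/\xi$, where $\chi$ is of Gevrey class $4/3$, vanishes for $\xi\le\gamma/2$ and equals one for $\xi\ge\gamma$. Then $w_1\in L^2$ and $|w_1(t)|\le Ce^{-c|t|^{3/4}}$ for $|t|\ge1$. Consequently
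\begin{equation}\label{eq:filt}
\cF(A)P=P\cF(A)=PAP,\qquad\cI(A)P=H^{-1}AP,\qquad P\cI(A)=0 .
\end{equation}
Splitting the integrals at $|t|=r/(2v)$ gives, for $A\in\A_Z$,
\begin{equation}\label{eq:loc}
\delta_r(\cF(A),Z)+\delta_r(\cI(A),Z)\le C|Z|\norm A\,e^{-r^\beta}.
\end{equation}
The operator $A_+=\cI([H,A])$ therefore satisfies
\begin{equation}\label{eq:plus}
A_+P=QAP,\quad PA_+=0,\quad\norm{A_+}\le C|Z|\norm A,\quad\delta_r(A_+,Z)\le C|Z|^2\norm Ae^{-r^\beta}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
Let $|Z|\le n=N^{\beta^2/4}$ and $\ell=N^{\beta/2}$. Split $Z$ into clusters of mutual distance larger than $\ell$, each of diameter at most $n\ell\le N^\beta$. A monomial in $\A_Z$ factorizes accordingly as $u=\pm u_1\cdots u_k$. With $u'=u_1\cdots u_{k-1}$, \eqref{eq:plus} gives
\[
Pu'u_kP=Pu'Pu_kP+Pu'(u_k)_+P .
\]
Up to an error $Cn^2e^{-\ell^\beta}$, the operator $(u_k)_+$ commutes or anticommutes with $u'$. Since $P(u_k)_+=0$, the last term is bounded by this error. By induction and \eqref{eq:ind}, $PuP$ is within $Cn^3e^{-\ell^\beta}$ of a multiple of $P$. Summing over at most $e^{Cn}$ monomials proves the claim with $\beta^2/4$ in place of $\beta$.
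\end{proof}

Fix a smooth function $0\le f\le1$ that equals one on $[-1,1]$ and is supported in $[-2,2]$. It satisfies $\norm{f(O)-f(O')}\le C\norm{O-O'}$ for self-adjoint $O,O'$.

\begin{proof}[Proof of Lemma~\ref{lem:inv}]
Put $O=\cF(A^*A)$ and $J=\cI(A)\,f(\vartheta^{-2}O)$. By \eqref{eq:filt}, $O$ commutes with $P$ and $\norm{OP}\le\vartheta^2$. Hence $f(\vartheta^{-2}O)P=P$, which gives $JP=H^{-1}AP$. Clearly $PJ=0$. The Cauchy-Schwarz inequality in $t$ yields
\[
\cI(A)^*\cI(A)\le\Bigl(\int|w_1|^2/w_0\Bigr)\,O ,
\]
and so $\norm J\le C\vartheta$. The bound on $\delta_r$ follows from \eqref{eq:loc}. For the last claim, write $J-J'$ as the sum of the differences of the truncations to $Z_{r+k+1}$ and $Z_{r+k}$, $k\geq0$. Then use $\norm{[H,O']}\le C|Y|\norm{O'}$ for $O'\in\A_Y$.
\end{proof}

\section{Proof that null terms are dominated by local ones}\label{app:dom}

We construct operators $q_{x,k}$, each localized around a single site, which dominate every quasi-local operator annihilating the ground space. This step uses only Assumption~\ref{as:gap}.

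Two rules for the classes $\cL$ will be used. If $O\in\cL(Z,m)$ and $\norm O\le\varepsilon^2\le1$, then
\begin{equation}\label{eq:rescale}
O/\varepsilon\in\cL(Z,Cm),
\end{equation}
as one sees by taking the geometric mean of the two available bounds on $\delta_r$. If $T\in\cL_0(Z,m)$, then $|T|^{1/2}\in\cL(Z,Cm)$, because $\norm{O^{1/4}-O'^{1/4}}\le\norm{O-O'}^{1/4}$ for positive operators.

\begin{lemma}\label{lem:dom}
There are integers $c_0\ge2$ and $M_0$ such that, with $M_k=M_0^{c_0^k}$, the following holds. There are positive operators $q_{x,k}\in\cL_0(\{x\},M_{k+1})$ such that every $O\in\cL(Z,M_k)$ with $OP=0$ satisfies
\[
O^*O\le\sum_{x\in Z}\Bigl(2M_k^3\,q_{x,k}+\sum_{l>k}e^{-M_{l-1}}q_{x,l}\Bigr).
\]
\end{lemma}

\begin{proof}
It suffices to find $c_0$ and, for every large $m$, positive operators $q_x\in\cL_0(\{x\},m^{c_0})$ with the following property. For each $O\in\cL(Z,m)$ with $OP=0$ there is $O_1\in\cL(Z,m^{c_0})$ with $O_1P=0$ and
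\begin{equation}\label{eq:onestep}
O^*O\le2m^3\sum_{x\in Z}q_x+2e^{-4m}O_1^*O_1 .
\end{equation}
Iterating \eqref{eq:onestep} along the scales $M_k$ proves the lemma.

Put
\[
r_0=\lceil m^{2+1/\beta}\rceil,\qquad n=C_{\mathrm V}m(1+r_0)^D,\qquad\ell=\lceil n^{3/\beta}\rceil,\qquad\delta=e^{-n^2}.
\]
The first three are bounded by fixed powers of $m$. If $n^3>N^\beta$, take $q_x=Q$ and $O_1=0$. This is allowed because $N\le m^{c_0}$ for large $c_0$. Assume from now on that $n^3\le N^\beta$.

\emph{Approximate local projections.}
For a monomial $u$ on at most $n$ sites, define $u_+$ as in \eqref{eq:plus} and let $u_-=(u-\omega(u)-u_+)Q$. Then $u_-P=u_+^*P=0$. By Lemma~\ref{lem:few},
\[
\norm{u-\omega(u)-u_+-u_-}=\norm{PuP-\omega(u)P}\le e^{-N^\beta}\le\delta .
\]
For each integer $r\le m^2(r_0+\ell)$ let
\[
Y_{x,r}=\sum_u\bigl(u_-^*u_-+u_+u_+^*\bigr),\qquad\Pi_{x,r}=f(\delta^{-2}Y_{x,r}).
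\]
The sum runs over the monomials on at most $n$ sites of $B_x(r)$, and there are at most $e^{n^2}$ of them. The operator $\Pi=\Pi_{x,r}$ is an even self-adjoint contraction with $\Pi P=P$. For each monomial in the sum, $\norm{u_-\Pi}$ and $\norm{\Pi u_+}$ are at most $2\delta$. Hence
\begin{equation}\label{eq:ltqo}
\norm{\Pi u\Pi-\omega(u)\Pi^2}\le5\delta .
\end{equation}
By \eqref{eq:plus}, for every $r'\geq0$ the operator $\Pi$ is within $e^{5n^2-r'^\beta}$ of an even self-adjoint contraction in $\A_{B_x(r+r')}$. For $r'=\ell$ this error is at most $\delta$. It follows that
\[
q_x=\sum_{r\le m^2(r_0+\ell)}(1-\Pi_{x,r})^2
\]
lies in $\cL_0(\{x\},m^{c_0})$ if $c_0$ is large.

\emph{Disjoint balls.}
Start with the balls $B_z(r_0+\ell)$, $z\in Z$. Whenever two balls with radii $R\ge R'$ intersect, replace them by the ball of radius $R+2R'$ around the centre of the first. By induction, a ball formed from $j$ original ones has radius at most $j^2(r_0+\ell)$. We end with disjoint balls $B_{x_i}(r_i+\ell)$, where $x_i\in Z$, such that the smaller balls $B_{x_i}(r_i)$ cover $Z_{r_0}$. Let $\hat\Pi$ be the product of the $\Pi_{x_i,r_i}$ in any order.

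A monomial in $\A_{Z_{r_0}}$ acts on at most $n$ sites and factorizes over the balls. Replace the factors of $\hat\Pi$ by their approximations on the disjoint balls and apply \eqref{eq:ltqo} to each factor. Summing over monomials, we find for each $A\in\A_{Z_{r_0}}$ a number $z$ with
\[
\norm{\hat\Pi^*A\hat\Pi-z\hat\Pi^*\hat\Pi}\le e^{Cn}\delta\norm A .
\]
Applying $\omega$ and using $\hat\Pi P=P$ shows that $|z-\omega(A)|$ obeys the same bound.

Take $A=O'^*O'$, where $O'$ is the truncation of $O$ to $Z_{r_0}$. Then $\norm{O-O'}\le e^{-10m}$, and $OP=0$ gives $\omega(A)\le e^{-20m}$. We conclude that $\norm{O\hat\Pi}\le e^{-4m}$. By \eqref{eq:rescale}, $O_1=e^{2m}O\hat\Pi$ lies in $\cL(Z,m^{c_0})$ for large $c_0$, and $O_1P=0$. Finally,
\[
\norm{O\psi}\le m\sum_i\norm{(1-\Pi_{x_i,r_i})\psi}+e^{-2m}\norm{O_1\psi}.
\]
There are at most $m$ balls, so squaring gives \eqref{eq:onestep}.
\end{proof}

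\section{Proof of the weighted estimates}\label{app:ct}

This appendix proves Proposition~\ref{prop:ct}. Fix $s>\max\{a+1,\,2c_0D+1\}$, and let $\nu\le c_0^{-3}/2$. For a weight $\phi$ put $\phi_k(x)=\min_{B_x(M_{k+2})}\phi$ and
\[
X_x=\sum_{k\ge0}M_{k+1}^{-s}\,e^{\phi_k(x)}\,q_{x,k},\qquad X=1+\sum_xX_x .
\]
The operator $X$ increases with $\phi$ and satisfies $XP=P$. We will take $\Gamma_\phi=X^\theta$ with $\theta\le1/4$. The monotonicity claim then follows from the operator monotonicity of $t\mapsto t^{2\theta}$.

\emph{Domination.}
There is an integer $c_1\ge2$, independent of $\nu$, such that
\begin{equation}\label{eq:wdom}
\exp\Bigl(\min_{Z_{m^{c_1}}}\phi\Bigr)\,|T|\le m^{c_1}\sum_{x\in Z}X_x\qquad\text{for all }T\in\cL_0(Z,m).
\end{equation}
To see this, apply Lemma~\ref{lem:dom} to $|T|^{1/2}$ with the smallest admissible $k$. For large $c_1$, both $M_{k+2}$ and $2M_k^3M_{k+1}^s$ are at most $m^{c_1}$, which handles the leading term. For $l>k$, use $\phi_l(x)\ge\phi(x)-M_{l+2}^\nu$ together with $e^{-M_{l-1}}M_{l+1}^s\exp(M_{l+2}^\nu)\le C$.

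Now fix $c_2$ as in the statement and require also $\nu\le\beta/(4c_1)$.

Assumption~\ref{as:stab} gives $\sum_xq_{x,k}\le CM_{k+1}^{a+1}H$. For $\phi=0$ we thus have $\sum_xX_x\le CH$, and \eqref{eq:wdom} gives $\sum_b|z_b||T_b|\le C[W]H$. This proves $\norm{H^{-1/2}WH^{-1/2}}\le C[W]$.

\emph{Parts (c) and (d).}
For (d), let $O=T^2/m^2$. Then $0\le O\le1$, and $O\le m^{c_1}e^{-\ell}X$ by \eqref{eq:wdom}. Hence $O\le O^{2\theta}\le(m^{c_1}e^{-\ell})^{2\theta}X^{2\theta}$, which is the claim.

For (c), let $\norm A\le1$. Since $q_{x,k}P=0$,
\[
\norm{X^\theta AP}^2\le\norm{PA^*XAP}\le1+\sum_{x,k}M_{k+1}^{-s}e^{\phi_k(x)}\norm{[q_{x,k},A]} .
\]
Write $d=d(x,Z)$. If $d\le M_{k+2}$, then $\phi_k(x)=0$, and there are at most $C|Z|M_{k+2}^D$ such sites $x$. Otherwise $M_{k+1}\le\sqrt d$, so the commutator is at most $CM_{k+1}e^{-cd^{\beta/2}}$, while $\phi_k(x)\le d^\nu$. The sum is therefore at most $C|Z|$.

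\emph{A commutator bound.}
Suppose that the oscillation of $\phi$ on each hull of $W$ is bounded by a constant. We claim that
\begin{equation}\label{eq:comm}
\norm{X^{-1/2}[W,X]X^{-1/2}}\le C[W].
\end{equation}
By polarization it suffices to bound $\langle\psi,[W,X]\psi\rangle$. Put $\xi_x=\langle\psi,X_x\psi\rangle$ and $\xi(Z)=\sum_{x\in Z}\xi_x$. For given $b,x,k$, let $d=d(x,Z_b)$ and
\[
t_{b,x,k}=M_{k+1}^{-s}e^{\phi_k(x)}\,|\langle\psi,[T_b,q_{x,k}]\psi\rangle| .
\]

First let $d\le m_b^{c_1}+M_{k+2}$. Then $B_x(M_{k+2})$ meets $\hat Z_b$, so $\phi_k(x)\le\min_{\hat Z_b}\phi+C$. By \eqref{eq:wdom} and the definition of $X_x$,
\[
e^{\phi_k(x)}\norm{T_b\psi}^2\le Cm_b^{c_1+1}\xi(Z_b),\qquad e^{\phi_k(x)}\norm{q_{x,k}\psi}^2\le M_{k+1}^{s+1}\xi_x .
\]
Bounding the commutator by $2\norm{T_b\psi}\norm{q_{x,k}\psi}$ gives
\[
t_{b,x,k}\le CM_{k+1}^{(1-s)/2}\,m_b^{c_1}\bigl(\xi_x+\xi(Z_b)\bigr).
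\]
Multiply by $|z_b|$ and sum over these pairs $b,x$. The result is at most $CM_{k+1}^{(1-s)/2}M_{k+2}^D[W]\,\xi(\Lambda)$, which is summable in $k$ by the choice of $s$.

Now let $d>m_b^{c_1}+M_{k+2}$, so that $m_b,M_{k+1}\le\sqrt d$. Truncating both operators at radius $d/3$ shows that $\norm{[T_b,q_{x,k}]}\le Ce^{-cd^{\beta/2}}$. By \eqref{eq:rescale}, $i[T_b,q_{x,k}]$ is $Ce^{-cd^{\beta/2}}$ times an element of $\cL_0(Z_b\cup\{x\},Cd)$, with a smaller $c$. On the hull of this element, $\phi\ge\phi(x)-Cd^{c_1\nu}$, and $c_1\nu\le\beta/4$. Hence \eqref{eq:wdom} gives
\[
t_{b,x,k}\le CM_{k+1}^{-s}\,e^{-cd^{\beta/2}}\bigl(\xi_x+\xi(Z_b)\bigr),
\]
again with a smaller $c$. These terms also sum to at most $C[W]\xi(\Lambda)$. This proves \eqref{eq:comm}.

The bound applies to $H$ itself. Following Kitaev~\cite[Appendix~D]{Kit}, write
\[
H=\sum_xQ\bigl(\cF(h_x)-\omega(h_x)\bigr)Q .
\]
By \eqref{eq:ind}, \eqref{eq:filt} and \eqref{eq:loc}, the summands lie in $\cL_0(\{x\},m)$ for a constant $m$. Every weight has bounded oscillation on their hulls.

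\emph{Parts (a) and (b).}
For any operator $K$ and $0<\theta\le1/4$,
\begin{equation}\label{eq:schur}
\norm{X^\theta KX^{-\theta}-K}\le C\theta\,\norm{X^{-1/2}[X,K]X^{-1/2}} .
\end{equation}
Indeed, with $\mathcal D=\ad_{\log X}$ the two operators are $(e^{\theta\mathcal D}-1)K$ and $2\sinh(\mathcal D/2)K$. The function $(e^{\theta u}-1)/(2\sinh(u/2))$ and its derivative are bounded by $C\theta e^{-|u|/8}$. Its Fourier transform therefore has $L^1$ norm at most $C\theta$. Since $e^{it\mathcal D}$ is conjugation by the unitary $X^{it}$, \eqref{eq:schur} follows.

By \eqref{eq:comm} and \eqref{eq:schur} we can fix $\theta$ so that, for all weights, $\Gamma_\phi H\Gamma_\phi^{-1}=H+K$ with $\norm K\le\gamma/2$. On $\ran Q$,
\[
O:=\Gamma_\phi H^{-1/2}\Gamma_\phi^{-1}=\frac1\pi\int_0^\infty u^{-1/2}(H+K+u)^{-1}\,du .
\]
The resolvent identity bounds $\norm{OH^{1/2}-1}$ and $\norm{H^{1/2}O-1}$ by
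\[
C\int_0^\infty u^{-1/2}(\gamma/2+u)^{-3/2}\,du<\infty .
\]
This gives (a). In the situation of (b), $\Gamma_\phi W\Gamma_\phi^{-1}=W+K'$ with $\norm{K'}\le C[W]$. Therefore
\[
\norm{O(W+K')O}\le C\norm{H^{-1/2}(W+K')H^{-1/2}}\le C[W]. \tag*{\qed}
\]

\section{Proof of the normal form}\label{app:kam}

We need a commutator estimate of the type used in~\cite{ADHH,YL}. The commutator of two interactions is the interaction formed by the commutators of intersecting terms. If $S$ has sizes at most $n$, then
\begin{equation}\label{eq:ad}
\frac1{k!}\norm{\ad_S^k\Psi}_{1/n}\le(81\,n\norm S_0)^k\,\norm\Psi_{2/n}.
\end{equation}
To prove it, distinguish whether the fixed site lies in the term of $S$ or in that of $\Psi$. For $\mu\le2/n$ and $\delta>0$ this gives
\[
\norm{[S,\Psi]}_\mu\le2e^2\norm S_0\bigl(n+(e\delta)^{-1}\bigr)\norm\Psi_{\mu+\delta}.
\]
Apply this $k$ times with $\delta=1/(kn)$, and use $k^k\le e^kk!$ and $4e^3<81$.

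\begin{proof}[Proof of Theorem~\ref{thm:nf}]
Put
\[
\kappa=\frac1{6c_2},\qquad p=\max\Bigl\{120c_2,\ 2q+20,\ \frac{2q+4}\beta\Bigr\},\qquad p'=4p+40 .
\]
Take $\bar w$ from Proposition~\ref{prop:lin}. Let $n_0\ge1/\mu$ be large, and set $n_{j+1}=n_j^{1+\kappa}$, $r_j=n_j^{\kappa/(8D)}$ and $\epsilon=n_0^{-p}$.

We show by induction that after $j$ steps the transformed Hamiltonian is
\begin{equation}\label{eq:inv}
K_j=E_j+H_0+\sum_bz_bT_b^{(j)}+R_j,\qquad\norm{R_j}_{1/n_j}\le n_j^{-p},
\end{equation}
where $E_j$ is a scalar and $T_b^{(j)}$ is the truncation of $T_b$ to $(Z_b)_{r_j}$. Each index $b$ is created in some step $l<j$. The terms created in step $l$ satisfy:
\begin{itemize}[nosep]
\item $|Z_b|\le n_l^{1+\kappa/2}$, and the family $(Z_b,|z_b|)$ has density at most $n_l^{15-p}$;
\item $T_b\in\cL_0(Z_b,m_b)$ with $m_b=\lceil n_{l+1}\rceil$, and $\norm{T_b}\le3$;
\item $\delta_r(T_b,Z_b)\le e^{-r^\beta/2}$ for $r\ge r_l$.
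\end{itemize}
It follows that $T_b^{(j)}$ has size at most $n_j$. It also follows that $W=\sum_bz_bT_b$ satisfies
\begin{equation}\label{eq:Wsmall}
[W]_2\le\sum_ln_l^{6c_2+15-p},
\end{equation}
which is as small as we like for large $n_0$. At the start, $K_0=H_0+V$ and $R_0=V$. We perform step $j$ as long as $n_j^2\le N^\beta$, and write $n=n_j$.

\emph{The generator.}
Let $\Phi$ be the part of $R_j$ with sizes at most $n^{1+\kappa/8}$. Call $b$ old if $m_b^{c_2}\le n$, and recent otherwise. Apply Proposition~\ref{prop:lin} to $\Phi$ and the old terms, and let $S_j=S$ and $K_{j+1}=e^SK_je^{-S}$. Then $81n_{j+1}\norm S_0\le n^{17-p}$.

A recent term was created in a step with $n_l\ge n^{1/(2c_2)}$. The interaction $W_{\mathrm{rec}}$ formed by the recent terms in \eqref{eq:inv} therefore has $\norm{W_{\mathrm{rec}}}_{2/n_{j+1}}\le n^{1-2\kappa p}$. We also have $\norm{K_j-E_j}_{2/n_{j+1}}\le n$. By \eqref{eq:lin}, up to a scalar,
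\begin{multline}\label{eq:new}
K_{j+1}=H_0+\sum_bz_bT_b^{(j)}+\sum_ky_kG_k\\
+(R_j-\Phi)+[S,W_{\mathrm{rec}}+R_j]+\sum_{k\ge2}\frac1{k!}\ad_S^k(K_j-E_j).
\end{multline}
By \eqref{eq:ad}, the second line has $\norm\cdot_{1/n_{j+1}}$ norm at most
\[
e^{-n^{\kappa/8}/2}+2n^{18-p-2\kappa p}+2n^{35-2p}\le\tfrac12n_{j+1}^{-p},
\]
since $\kappa p\ge20$.

\emph{The new null terms.}
Fix $k$, and let $G=G_k-\omega(G_k)$ and $A=[H_0,G]$. We have
\[
\norm{HGP}^2\le\norm{GP}\,\norm{[H,[H,G]]}\le Cn^{4-p'} .
\]
Hence Lemma~\ref{lem:inv} applies to $A$ with $\vartheta=Cn^{2-p'/2}$. It gives an operator $J$ with $\norm J\le C\vartheta$, $PJ=0$ and $JP=QGP+O(e^{-N^\beta})$. By Lemma~\ref{lem:few}, the self-adjoint operator $O=G-J-J^*$ satisfies $\norm{OP}\le Ce^{-N^\beta}$. So $T_k=QOQ$ is within $Ce^{-N^\beta}$ of $O$, and
\[
\norm{G-T_k}\le n^{3-p'/2},\qquad\delta_r(T_k,Y_k)\le n^{p'+C}e^{-r^\beta}.
\]
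For large $n_0$, the terms $y_kT_k$ with the sets $Y_k$ have the three properties listed above. We add them to the sum in \eqref{eq:inv}.

Put into $R_{j+1}$ the second line of \eqref{eq:new}, the terms $y_k(G_k-\omega(G_k)-T_k^{(j+1)})$, and the terms $z_b(T_b^{(j)}-T_b^{(j+1)})$. The last two families have sizes at most $n_{j+1}$. Their norms are at most $Cn^{19-p-p'/2}$ and $n^2e^{-r_j^\beta/2}$, respectively. This proves \eqref{eq:inv} for $j+1$. If $V$ is self-adjoint, we take $S$ anti-self-adjoint and the $y_k$ real, and $R_{j+1}$ is again self-adjoint.

\emph{The last step.}
At the first $j$ with $n_j^2>N^\beta$, write $K_j=E+H+W+R$ with $W=\sum_bz_bT_b$. Then
\[
\norm R\le Nn_j^{-p}+Ne^{-r_j^\beta/2}+\norm\Delta\le N^{-q}.
\]
The bound on $W$ follows from \eqref{eq:Wsmall} and Proposition~\ref{prop:ct}. Next, $\sum_j\norm{S_j}_{0,q}\le\sum_jn_j^{2q+15-p}\le1$. Finally, regard $A\in\A_Y^+$ as an interaction with one term. By \eqref{eq:ad}, conjugation with $e^{S_j}$ maps the norm with index $1/n_j$ to the one with index $1/n_{j+1}$ at the cost of a factor $1+n_j^{-1}$. All terms that arise contain $Y$, so the interaction norm bounds the operator norm. This gives $\norm{U^{-1}AU}\le2e^{\mu|Y|}\norm A$.
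\end{proof}

\section{Proof of the stability theorem}\label{app:split}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use Theorem~\ref{thm:nf} with $q=1$, and let $\norm V_\mu$ be at most one third of its $\epsilon$. For $|z|\le3$, \eqref{eq:res} shows that $H_0+zV$ has $g$ eigenvalues in a disc of radius $1/N$. All others lie to the right of its centre by at least $3\gamma/4-1/N$. It remains to improve the radius. We combine analyticity with finite-order perturbation theory, in the spirit of~\cite{LL}.

Let $\bar E(z)$ be the mean of the $g$ low eigenvalues, and let $\sigma(z)\le1$ be their largest distance from $\bar E(z)$. This is the spectral radius of the analytic matrix function $(H_0+zV-\bar E(z))P_{zV}$. Hence $\log\sigma$ is subharmonic~\cite{Ves}. We show below that
\begin{equation}\label{eq:small}
\sigma(z)\le e^{-N^c}\qquad\text{for }|z|\le N^{-2}.
\end{equation}
The maximum principle on the annulus $N^{-2}\le|z|\le2$ then gives
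\[
\log\sigma(1)\le-N^c\,\frac{\log2}{\log(2N^2)},
\]
which proves the theorem with $E=\bar E(1)$ and a smaller $c$.

To prove \eqref{eq:small}, let $k$ be the largest integer with $C_{\mathrm V}k^2(1+k^2)^D\le N^\beta$. Let $V'$ be the part of $V$ with sizes at most $k$, so that $\norm{V-V'}\le Ne^{-\mu k}$. For $A\in\A_Z^+$ let $\cI'(A)$ be the truncation of $\cI(A)$ to $Z_k$. Then $\norm{\cI'(A)}\le C\norm A$. If $|Z|\le N^\beta$, then \eqref{eq:filt}, \eqref{eq:loc} and Lemma~\ref{lem:few} give
\begin{equation}\label{eq:approxinv}
\norm{H\cI'(A)P-(A-\omega(A))P}\le CN^2e^{-k^\beta}\norm A .
\end{equation}
Put $O_0=1$, and for $1\le i\le k$ define
\[
Y_i=-V'O_{i-1}+\sum_{l=1}^{i-1}e_lO_{i-l},\qquad e_i=-\omega(Y_i),\qquad O_i=\cI'(Y_i),
\]
where $\cI'$ acts term by term. Each term of $Y_i$ and $O_i$ is supported within distance $ik$ of a set of at most $ik$ sites, so \eqref{eq:approxinv} applies. Comparison with the Catalan recursion bounds the sum of the norms of these terms by $(CN)^i$.

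Let $O=\sum_{i=0}^kz^iO_i$ and $e=\sum_{i=1}^kz^ie_i$. For $1\le i\le k$, the coefficient of $z^i$ in $(H+zV'-e)OP$ is $(HO_i-Y_i-e_i)P$, which is controlled by \eqref{eq:approxinv}. The higher coefficients are at most $(CN)^i$. For $|z|\le N^{-2}$ we obtain
\[
\norm{(H_0+zV-E_0-e)OP}\le e^{-N^c},\qquad\norm{O-1}\le C/N .
\]
For such $z$ we have $\norm{zV+\Delta}\le C/N$. A normalized left eigenvector $\chi$ for a low eigenvalue $\zeta$ therefore has $\norm{Q\chi}\le C/N$, and so $\norm{\chi^*OP}\ge1/2$. Hence $|\zeta-E_0-e|\le2e^{-N^c}$, which gives \eqref{eq:small}.
\end{proof}

\section{Proof of the sufficient conditions}\label{app:ex}

\begin{proof}[Proof of Proposition~\ref{prop:ex}]
Let the $T_x$ satisfy \eqref{eq:T}, and let $T=\sum_xT_x$.

(a) Take $a>\alpha+D+1$. Differences of successive truncations represent $T$ by an interaction with $\norm T_{\alpha,0}\le C$. The operator $\Delta$, regarded as a single term on $\Lambda$, has $\norm\Delta_{\alpha,0}\le\epsilon_1/2$ for large $N$. So for $0\le t\le t_0=\epsilon_1/(2C)$, the $g$-th and $(g+1)$-th eigenvalues of
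\[
H-tT=H_0-E_0-\Delta-tT
\]
differ. This operator vanishes on $\ran P$. Its lowest eigenvalue on $\ran Q$ is positive at $t=0$ and therefore cannot reach zero. Hence $t_0T\le H$.

(b) This is the telescoping argument of~\cite{BH,MZ}. Redefine $P_{x,2r}=P$ for $r>N^\beta$. The operator $O=|T_x|^{1/2}$ satisfies $OP=0$ and $\delta_r(O,\{x\})\le C(1+r)^{-a/4}$. Applying LTQO to the square of its truncation gives $\norm{OP_{x,2r}}\le C(1+r)^{-a/4}$. The projections decrease with $r$, so
\[
O=O(1-P_{x,0})+\sum_{r\ge0}OP_{x,2r}(1-P_{x,2r+2}).
\]
For $a>4$, the Cauchy-Schwarz inequality gives $|T_x|\le C\sum_r(1+r)^{-a/4}(1-P_{x,2r})$. Moreover,
\[
\sum_x(1-P_{x,2r})\le(2+r)^CH .
\]
For $r\le N^\beta$ this follows from the local gaps, and otherwise from $NQ\le NH/\gamma$. Summing over $x$ proves the claim for large $a$.

(c) We use the doubling trick, see~\cite{Has}. In terms of Majorana operators, $H_0$ is given by a real antisymmetric matrix $\mathsf M$ of finite range with $|\mathsf M|\ge\gamma$. The matrix $\mathsf J=\mathsf M|\mathsf M|^{-1}$ has exponentially decaying entries~\cite{CT}. Up to a constant, its quadratic operator is the quasi-particle number $\mathcal N\le H/\gamma$.

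Add a second copy of the system with the matrix $-\mathsf J$ and number operator $\mathcal N'$. The matrices
\[
\mathsf J_0=\begin{pmatrix}\mathsf J&0\\0&-\mathsf J\end{pmatrix},\qquad\Sigma=\begin{pmatrix}0&1\\-1&0\end{pmatrix}
\]
anticommute and square to $-1$. Hence conjugation by $\exp(\frac\pi4\mathsf J_0\Sigma)$ maps $\mathsf J_0$ to $\Sigma$. The corresponding Bogoliubov unitary is generated by an exponentially decaying pair interaction. By the Lieb-Robinson bound~\cite{NSY18}, it preserves the locality bounds in \eqref{eq:T} up to a constant. It maps $\mathcal N+\mathcal N'$ to an on-site number operator, to which (b) applies. Therefore $T\le C(\mathcal N+\mathcal N')$. Restricting to states with $\mathcal N'=0$ gives $T\le CH/\gamma$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ADHH} D. Abanin, W. De Roeck, W. W. Ho, F. Huveneers, \emph{A rigorous theory of many-body prethermalization for periodically driven and closed quantum systems}, Commun. Math. Phys. 354, 809 (2017).
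\bibitem{BRF} S. Bachmann, W. De Roeck, M. Fraas, \emph{The adiabatic theorem and linear response theory for extended quantum systems}, Commun. Math. Phys. 361, 997 (2018).
\bibitem{BMNS} S. Bachmann, S. Michalakis, B. Nachtergaele, R. Sims, \emph{Automorphic equivalence within gapped phases of quantum lattice systems}, Commun. Math. Phys. 309, 835 (2012).
\bibitem{BKNS} N. Bansal, N. Korula, V. Nagarajan, A. Srinivasan, \emph{Solving packing integer programs via randomized rounding with alterations}, Theory Comput. 8, 533 (2012).
\bibitem{BH} S. Bravyi, M. B. Hastings, \emph{A short proof of stability of topological order under local perturbations}, Commun. Math. Phys. 307, 609 (2011).
\bibitem{BHM} S. Bravyi, M. B. Hastings, S. Michalakis, \emph{Topological quantum order: stability under local perturbations}, J. Math. Phys. 51, 093512 (2010).
\bibitem{Cam} E. Campbell, \emph{Random compiler for fast Hamiltonian simulation}, Phys. Rev. Lett. 123, 070503 (2019).
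\bibitem{CT} J. M. Combes, L. Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Commun. Math. Phys. 34, 251 (1973).
\bibitem{DKLOR} W. De Roeck, V. Khemani, Y. Li, N. O'Dea, T. Rakovszky, \emph{LDPC stabilizer codes as gapped quantum phases: stability under graph-local perturbations}, arXiv:2411.02384.
\bibitem{DRS} W. De Roeck, M. Salmhofer, \emph{Persistence of exponential decay and spectral gaps for interacting fermions}, Commun. Math. Phys. 365, 773 (2019).
\bibitem{DRSch} W. De Roeck, M. Sch\"utz, \emph{An exponentially local spectral flow for possibly non-self-adjoint perturbations of non-interacting quantum spins, inspired by KAM theory}, arXiv:1512.07612.
\bibitem{Has} M. B. Hastings, \emph{The stability of free Fermi Hamiltonians}, J. Math. Phys. 60, 042201 (2019).
\bibitem{HK} M. B. Hastings, T. Koma, \emph{Spectral gap and exponential decay of correlations}, Commun. Math. Phys. 265, 781 (2006).
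\bibitem{HW} M. B. Hastings, X.-G. Wen, \emph{Quasiadiabatic continuation of quantum states}, Phys. Rev. B 72, 045141 (2005).
\bibitem{Kit} A. Kitaev, \emph{Anyons in an exactly solved model and beyond}, Ann. Phys. 321, 2 (2006).
\bibitem{LL} M. F. Lapa, M. Levin, \emph{Stability of ground state degeneracy to long-range interactions}, arXiv:2107.11396.
\bibitem{LR} E. H. Lieb, D. W. Robinson, \emph{The finite group velocity of quantum spin systems}, Commun. Math. Phys. 28, 251 (1972).
\bibitem{MZ} S. Michalakis, J. P. Zwolak, \emph{Stability of frustration-free Hamiltonians}, Commun. Math. Phys. 322, 277 (2013).
\bibitem{Mos} J. Moser, \emph{A rapidly convergent iteration method and non-linear partial differential equations I}, Ann. Scuola Norm. Sup. Pisa 20, 265 (1966).
\bibitem{NSY18} B. Nachtergaele, R. Sims, A. Young, \emph{Lieb-Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems}, Contemp. Math. 717, 93 (2018).
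\bibitem{NSY22} B. Nachtergaele, R. Sims, A. Young, \emph{Quasi-locality bounds for quantum lattice systems. Part II}, arXiv:2010.15337.
\bibitem{QW} Y. Qiu, Z. Wang, \emph{Ground subspaces of topological phases of matter as error correcting codes}, Ann. Phys. 422, 168318 (2020).
\bibitem{Teu} S. Teufel, \emph{Lossless propagation bounds for long-range fermionic interactions}, arXiv:2611.03441.
\bibitem{TW} S. Teufel, T. Wessel, \emph{Lieb-Robinson bounds, automorphic equivalence and LPPL for long-range interacting fermions}, arXiv:2507.03319.
\bibitem{Ves} E. Vesentini, \emph{On the subharmonicity of the spectral radius}, Boll. Un. Mat. Ital. (4) 1, 427 (1968).
\bibitem{YL} C. Yin, A. Lucas, \emph{Low-density parity-check codes as stable phases of quantum matter}, arXiv:2411.01002.
\end{thebibliography}

\end{document}
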